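\documentclass{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{\it Remark\/}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}

\title{Ample Cotangent Bundles from Translates\\ of Arbitrary Smooth Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take any $c\geqslant N/2$ smooth hypersurfaces of high degree in $\PP^N$. We prove that the intersection of their general translates under the linear group has ample cotangent bundle. The bound on the degrees depends only on $N$. Thus, in the conjecture of O.~Debarre, the hypersurfaces need not be generic: only their relative position has to be.
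\end{abstract}

\section{Introduction}

We study how much genericity a complete intersection needs in order to have ample cotangent bundle. The question comes from a conjecture of O.~Debarre \cite{Deb05}. In \cite{Bro10}, D.~Brotbek gave two kinds of evidence for it. He proved that the expected inequalities between Chern classes hold, whatever the equations are. He also obtained hyperbolic complete intersections by taking generic hypersurfaces and moving them with the linear group. After further partial results (\cite{Bro14}, \cite{Bro16}), the conjecture was proved by Brotbek and L.~Darondeau, and by S.-Y.~Xie.

\begin{theorem}\label{BDX}
\emph{(\cite{BD18}, \cite{Xie18})}
The intersection of $c\geqslant N/2$ general hypersurfaces of sufficiently high degrees in $\PP^N$ has ample cotangent bundle.
\end{theorem}

The bound on $c$ is optimal, by a theorem of M.~Schneider.

\begin{theorem}
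\emph{(\cite{Sch92})}
A smooth subvariety of $\PP^N$ with ample cotangent bundle has dimension at most $N/2$.
\end{theorem}

Both proofs of Theorem \ref{BDX} construct symmetric differentials for special deformations of Fermat equations, and conclude by openness of ampleness. Better degree bounds were obtained by Y.~Deng \cite{Den20} and, in higher codimension, by I.~Coskun and E.~Riedl \cite{CR18}. In all these statements the hypersurfaces themselves are generic.

We show that the hypersurfaces can be prescribed. \emph{If $H_1,\dots,H_c\subset\PP^N$ are arbitrary smooth hypersurfaces of degree at least $\delta(N)$, with $c\geqslant N/2$, then $g_1H_1\cap\dots\cap g_cH_c$ has ample cotangent bundle for general $g_1,\dots,g_c\in GL_{N+1}(\CC)$.} This follows from Theorem \ref{main}, which also allows an ambient subvariety and a negative twist proportional to the degrees. It implies Theorem \ref{BDX}, and its proof does not use that theorem. The number of parameters that have to be generic no longer depends on the degrees. The closest earlier result on translates that we know of is due to Debarre and E.~Izadi \cite{DI05}, and concerns the theta divisor of a general abelian fourfold. Our constant $\delta(N)$ is not explicit.

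The proof degenerates one $g_i$ at a time to the projection from a line $\ell$. This reduces the problem to a statement about a single hypersurface $H$: its cotangent bundle is very positive on every curve that is almost contracted by this projection. The curves that are exactly contracted are the plane sections through $\ell$, and they are treated in Proposition \ref{plane}. The general case, Theorem \ref{key}, is the main difficulty. There we differentiate with respect to the parameters of $\ell$, an idea that we borrow from L.~Ein, O.~K\"uchle and R.~Lazarsfeld \cite{EKL95}. We never write down a symmetric differential, and we do not have to determine a base locus: it is enough to have sections generating most of a symmetric power.

We work over $\CC$ and assume $N\geqslant 3$. We put $V=\CC^{N+1}$ and $G=GL(V)$. Varieties and curves are integral. For a vector bundle $E$, $\PP(E)$ is the bundle of its one dimensional quotients. We write $h$ for the hyperplane class and for all its pullbacks, and we often use additive notation for line bundles. Constants implied by $O(\cdot)$ depend only on $N$.

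\section{Preliminaries}

In Sections 2 to 4, $H=(F=0)\subset \PP^N$ is a smooth hypersurface of degree $d>N+1$, and $F_a=\partial F/\partial z_a$.

\subsection{The twisted cotangent bundle}

Put $\cE=\Omega_H(2)$ and $r=N-1$, its rank. The dual $\cE^*$ is the subbundle of $\Lambda^2V\otimes\cO_H$ whose fibre at $x$ consists of the $x\wedge w$ with $dF_x(w)=0$. Thus $\cE$ is globally generated. The vector fields $F_a\partial_{z_b}-F_b\partial_{z_a}$ generate $T_H(d-2)$, so that
\begin{equation}\label{sub}
\cE\ \text{ is a subbundle of a direct sum of copies of }\ \cO_H(d).
\end{equation}
The Euler and conormal sequences give the total Segre class
$$s(\cE)=(1-2h)(1+(d-2)h)(1-h)^{-N-1}.$$
We will only use that $s_i(\cE)=O(d^i)h^i$.

We also need the algebraic Morse inequality (\cite{Laz04}, 2.2.15 and 2.2.33).

\begin{theorem}\label{morse}
If $A$ and $A'$ are nef line bundles on a projective variety of dimension $p$, then
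$$\limsup_{m\to\infty}\ \frac{p!}{m^p}\,h^0(m(A-A'))\geqslant A^p-pA^{p-1}\cdot A'.$$
\end{theorem}

\subsection{Moving subvarieties}

Fix a countable algebraically closed field $k_0\subset \CC$ containing the coefficients of $F$.

\begin{definition}
A subvariety of $H$ is \emph{moving} if it lies in no proper closed subset of $H$ defined over $k_0$. A line is \emph{generic} if it lies in no proper closed subset of the Grassmannian defined over $k_0$.
\end{definition}

A very general line is generic. A generic line meets $H$ transversally, and its $d$ points of intersection with $H$ are moving. A subvariety containing a moving point is moving. Conversely, very general points and very general linear curve sections of a moving subvariety are moving.

The following is standard (see \cite{BDELU17}, Section 1).

\begin{lemma}\label{gonality}
Let $\Gamma\subset H$ be a moving curve, with normalization $\Gamma'$. Then $K_{\Gamma'}-(d-N-1)h$ is effective, and every nonconstant map $\Gamma'\to\PP^1$ has degree greater than $d-N$. In particular, moving subvarieties of positive dimension have degree greater than $d-N$.
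\end{lemma}

\begin{proof}
The curve $\Gamma'$ is a geometric generic fibre of a smooth family $\mathcal C\to S$ defined over $k_0$, with $S$ smooth and with a dominant map $\mathcal C\to H$. The bundle $T_{\mathcal C}|_{\Gamma'}$ is an extension of a trivial bundle by $T_{\Gamma'}$, and it generically surjects onto $T_H|_{\Gamma'}$. Choosing $N-2$ general directions in the trivial bundle and taking the determinant, we get a nonzero section of $K_{\Gamma'}-K_H$. It follows that any $d-N$ points of a suitable dense open subset of $\Gamma'$ impose independent conditions on $|K_{\Gamma'}|$. By Riemann--Roch, the points of a general fibre of a map to $\PP^1$ do not.
\end{proof}

Let $\mathfrak D$ be the space of derivations of $\CC$ that vanish on $k_0$. They act on polynomials through their coefficients. Since they kill $F$, they act on the sheaf $\cO_H$. They also act on the local sections of any vector bundle defined over $k_0$, componentwise in a frame defined over $k_0$.

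\begin{lemma}\label{separate}
Let $(R,\mathfrak n)$ be the local ring of $H$ at the generic point of a moving subvariety. If $u\in\mathfrak n$ and $\partial u\in\mathfrak n$ for all $\partial\in\mathfrak D$, then $u\in\mathfrak n^2$.
\end{lemma}

\begin{proof}
Let $K_0$ be the function field of $H$ over $k_0$, and let $\kappa=R/\mathfrak n$. As the subvariety is moving, $R$ is a localization of $K_0\otimes_{k_0}\CC$. The extension $\kappa/K_0$ is separable, so the conormal map
$$\mathfrak n/\mathfrak n^2\to \kappa\otimes_R\Omega_{R/K_0}=\kappa\otimes_\CC\Omega_{\CC/k_0}$$
is injective (\cite{Mat86}, Theorems 25.2 and 26.9). Finally, $\mathfrak D$ is the dual of $\Omega_{\CC/k_0}$.
\end{proof}

\subsection{Castelnuovo's argument}

Let $\Gamma\subset\PP^N$ be a curve of degree $\nu\geqslant 2$, with normalization $\Gamma'$, and let $\Sigma$ be a general hyperplane section. For a line bundle $A$ on $\Gamma'$, the restriction of $H^0(A)$ to $\Sigma$ has rank
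$$\rho(A)=h^0(A)-h^0(A-h).$$

\begin{lemma}\label{castelnuovo}
If $q\geqslant1$ and $K_{\Gamma'}-qA$ is effective, then $\rho(A)\leqslant 1+\nu/q$.
\end{lemma}

\begin{proof}
By the uniform position theorem (\cite{ACGH85}, Chapter III), any $\rho(A)$ points of $\Sigma$ impose independent conditions on $|A|$. Suppose that $q(\rho(A)-1)\geqslant \nu-1$. Given $p\in\Sigma$, split $\Sigma\setminus\{p\}$ into $q$ sets of at most $\rho(A)-1$ points. A product of $q$ sections of $A$ then vanishes on $\Sigma\setminus\{p\}$ and not at $p$. Hence $\rho(qA)=\nu$, and Riemann--Roch gives $h^0(K_{\Gamma'}-qA+h)=h^0(K_{\Gamma'}-qA)>0$. This is impossible, since $h^0(h)\geqslant2$.
\end{proof}

We deduce that moving subvarieties of degree comparable to $d$ come from the ambient space. Related statements are proved by N.~Chen and D.~Yang \cite{CY25} for subvarieties of a general hypersurface, also by Castelnuovo theory.

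\begin{lemma}\label{lowdegree}
For every $K$ there is $K'$, depending only on $K$ and $N$, with the following property. If $d\geqslant K'$ and $B\subset H$ is a moving subvariety of dimension $b\geqslant 1$ and degree at most $Kd$, then $B$ lies in a subvariety of $\PP^N$ of dimension at most $b+1$ and degree at most $K'$.
\end{lemma}

\begin{proof}
Fix $j$ such that $\binom{j+b+2}{b+2}>(K+1)(j+1)^{b+1}$ for all $b\leqslant N$. Cut a resolution $B'$ of $B$ successively by $b-1$ very general hyperplanes. We end with the normalization $\Gamma'$ of a moving curve. For $1\leqslant i\leqslant j$, Lemma \ref{gonality} allows us to apply Lemma \ref{castelnuovo} to $A=ih$ with $q=\lfloor (d-N-1)/i\rfloor$. For $d$ large this gives $\rho(ih)\leqslant 1+2Ki$, and so $h^0(\Gamma',jh)\leqslant (K+1)(j+1)^2$. The restriction sequences then yield
$$h^0(B',jh)\leqslant (K+1)(j+1)^{b+1}.$$
Consider the zero set of all forms of degree $j$ vanishing on $B$, and let $Y$ be a component of it containing $B$. Then $\deg Y\leqslant j^N$. The Hilbert functions of $Y$ and $B$ agree in degree $j$, and that of $Y$ is at least $\binom{j+\dim Y}{\dim Y}$. Thus $\dim Y\leqslant b+1$.
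\end{proof}

\section{Plane sections through a generic line}

From now on we put
$$\beta=\frac1{80N^4},\qquad \tau=\lfloor\beta d\rfloor .$$
In the next statement the plane is arbitrary, provided that it contains the line.

\begin{proposition}\label{plane}
Suppose that $d$ is large with respect to $N$. Let $\ell$ be a generic line and $\Pi$ a plane containing $\ell$. Then $\Gamma=H\cap\Pi$ is integral and $\cE(-2\tau)|_\Gamma$ is ample.
\end{proposition}

\begin{proof}
The plane curve $\Gamma$ is transverse to $\ell$, so it is reduced. Each component meets $\ell$, hence is moving and has degree greater than $d-N\geqslant d/2$. So $\Gamma$ is irreducible. Let $\Gamma'$ be its normalization, and put $j=\lceil d/(2N+1)\rceil$.

We first show that the $F_a$ have no syzygy of degree $j$ on a general line of $\Pi$. Let $\mathcal S$ be the kernel of $(F_a):V\otimes\cO_{\PP^N}\to\cO_{\PP^N}(d-1)$. It is the pullback of $\Omega_{\PP^N}(1)$ by the gradient map, which is finite. Hence it is semistable (\cite{HL10}, Lemma 3.2.2), of slope $-(d-1)/N$. By the Grauert--M\"ulich theorem (\cite{HL10}, Theorem 3.0.1), consecutive degrees in its splitting on a general line differ by at most one. For $d$ large they are therefore all less than $-j$. The lines on which $\mathcal S(j)$ has no section thus form a nonempty open set defined over $k_0$. This set contains $\ell$, and hence a general line of $\Pi$.

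Suppose now that $\cE(-2\tau)|_\Gamma$ is not ample. By Hartshorne's criterion (\cite{Laz04}, 6.4.15), $\cE|_{\Gamma'}$ has a quotient bundle $\mathcal Q$ of some rank $k\geqslant1$ and of slope at most $2\tau d$. The line bundle $A=\det\mathcal Q$ is globally generated, and
$$\deg A\leqslant \frac{d^2}{40N^3}.$$
The bundle $\mathcal Q^*\otimes A=\Lambda^{k-1}\mathcal Q$ is also globally generated, so $\cE^*\otimes A\subset \Lambda^2V\otimes A$ has a nonzero section. Contract it with a coordinate that is not identically zero on $\Gamma$, say $z_0$. After renumbering we obtain $v_0,\dots,v_N\in H^0(\Gamma',A)$ with
$$v_0=0,\qquad v_1\neq0,\qquad \sum_a v_aF_a=0.$$

Put $u=d-N-1-2Nj$. For $d$ large we have $d/(3N)\leqslant u<d$, so that
$$h^0(\Gamma',uh)\geqslant\binom{u+2}{2}>\frac{d^2}{18N^2}>2N\deg A .$$
Thus $uh-2NA$ is effective. By Lemma \ref{gonality}, so is $K_{\Gamma'}-2N(A+jh)$, and Lemma \ref{castelnuovo} gives
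$$\rho(A+jh)\leqslant 1+\frac d{2N}\leqslant j+1+\frac j{2N}.$$

Take a general line $\ell'\subset\Pi$ and put $\Sigma=\Gamma\cap\ell'$. Let $S_j$ be the space of forms of degree $j$ on $\ell'$, and let $U$ be the restriction of $H^0(A+jh)$ to $\Sigma$. The space $U$ contains all the $v_aS_j$. The subspace $v_1S_j$ has dimension $j+1$, hence codimension at most $j/(2N)$. Consequently the map
$$S_j\to (U/v_1S_j)^{N-1},\qquad P\mapsto (Pv_a)_{a\geqslant 2},$$
has a nonzero element $P_1$ in its kernel. We get forms $P_a\in S_j$, with $P_0=0$, such that $P_1v_a=P_av_1$ on $\Sigma$. Then $\sum P_aF_a$ vanishes on $\Sigma$, so it equals $QF$ on $\ell'$ for some form $Q$. By Euler's formula, $(P_a-Qz_a/d)_a$ is a syzygy of degree $j$ on $\ell'$, and so it is zero. Taking $a=0$ gives $Q=0$. Taking $a=1$ then gives $P_1=0$, a contradiction.
\end{proof}

\section{Almost contracted curves}

Let $\ell$ be a generic line. Let $\tilde H$ be the blow-up of $H$ at the $d$ points of $H\cap\ell$, with exceptional divisor $E$, and put $f=h-E$. The projection from $\ell$ is a flat morphism $\varphi:\tilde H\to\PP^{N-2}$ with $\varphi^*\cO(1)=f$. Its fibres are the curves of Proposition \ref{plane}. We now extend that proposition to all curves on which $f$ is small.

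\begin{theorem}\label{key}
There are a rational number $0<\alpha<1$ and an integer $d_0$, depending only on $N$, with the following property. Let $H$ be a smooth hypersurface of degree $d\geqslant d_0$ and let $\ell$ be a generic line. Let $x:C'\to H$ be a nonconstant map from a smooth projective curve, lifted to $\tilde H$, and let $L$ be a line bundle quotient of $x^*\cE$. Then
$$\deg L\geqslant\alpha d\,(h\cdot C')\qquad\text{or}\qquad f\cdot C'\geqslant\alpha\,(h\cdot C').$$
\end{theorem}

\begin{remark}
For fixed $H$ and $\ell$, Proposition \ref{plane} and relative ampleness give such an $\alpha$. The point is that $\alpha$ does not depend on $d$.
\end{remark}

We argue by contradiction. For the rest of this section, suppose given a sequence of data $(H,k_0,\ell,x,L)$ with $d\to\infty$ and
\begin{equation}\label{bad}
\deg L\leqslant\varepsilon d\,(h\cdot C'),\qquad f\cdot C'\leqslant\varepsilon\,(h\cdot C'),\qquad\varepsilon\to0 .
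\end{equation}
We omit the index of the sequence, and we discard finitely many terms whenever needed. A quantity is \emph{bounded} if it is bounded along the sequence. Put $C=x(C')$. Since $E\cdot C'>0$, the curve $C$ meets $\ell$, so it is moving.

Let $n$ be the least integer such that, along some subsequence, $C$ lies in a subvariety $Y\subset\PP^N$ of dimension $n$ and of bounded degree. The case $Y=\PP^N$ is allowed. We pass to this subsequence and fix an integer $K$ with $\deg Y\leqslant K$. By Lemma \ref{gonality}, $Y\not\subset H$. By minimality of $n$ and B\'ezout's theorem, a form of bounded degree that does not vanish on $Y$ does not vanish on $C$.

\begin{lemma}\label{fields}
There are an integer $0\leqslant e\leqslant NK$ and a set $\Xi$ of derivations of $\CC[z_0,\dots,z_N]$ with the following properties.
\begin{enumerate}
\item Each $\xi\in\Xi$ is a finite combination of elements of $\mathfrak D$ with coefficients that are forms of degree $e$. It kills $F$ and preserves the ideal of $Y$.
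\item Let $B'$ be a variety with $C\subset B'\subset Y\cap H$. The local ring $(\cO,\mathfrak m)$ of the scheme $Y\cap H$ at the generic point of $B'$ is regular. The $\mathfrak m$-adic order of a nonzero $u\in\cO$ is the least $j$ such that $\xi_1\cdots\xi_ju\notin\mathfrak m$ for some $\xi_1,\dots,\xi_j\in\Xi$.
\end{enumerate}
In 2, the derivations are dehomogenized by a coordinate not vanishing on $C$.
\end{lemma}

\begin{proof}
Let $I$ be the ideal of $Y$. General projections of $Y$ onto hypersurfaces give forms $G_1,\dots,G_{N-n}\in I$, of degree at most $K$, that generate $I$ at the generic point of $Y$. Let $k$ be the rank at that point of the matrix $(\partial G_j)$, where $\partial$ runs over $\mathfrak D$. After renumbering, there are $\partial_1,\dots,\partial_k\in\mathfrak D$ with $J=\det(\partial_iG_j)_{i,j\leqslant k}\notin I$. If $k=0$ we put $J=1$. The form $J$ has degree $e=\sum_{j\leqslant k}\deg G_j\leqslant NK$, so it does not vanish on $C$. Let $\Xi$ consist of the derivations
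$$\xi_\partial(P)=\det\begin{pmatrix}
\partial_1G_1&\cdots&\partial_1G_k&\partial_1P\\
\vdots&&\vdots&\vdots\\
\partial_kG_1&\cdots&\partial_kG_k&\partial_kP\\
\partial G_1&\cdots&\partial G_k&\partial P
\end{pmatrix},\qquad \partial\in\mathfrak D .$$
By definition of $k$, we have $\xi_\partial(G_j)\in I$ for all $j$. If $P\in I$, then $QP\in(G_1,\dots,G_{N-n})$ for some $Q\notin I$, and it follows that $\xi_\partial(P)\in I$. This proves 1.

For 2, note that $B'$ is moving. Let $(R,\mathfrak n)$ be the local ring of $H$ at its generic point, with residue field $\kappa$. Suppose that $u\in\mathfrak n$ and that $\xi u\in\mathfrak n$ for all $\xi\in\Xi$. Since $J$ is a unit in $R$, the map $\mathfrak D\to\kappa$, $\partial\mapsto\partial u$, is a $\kappa$-linear combination of the maps $\partial\mapsto\partial G_j$. By Lemma \ref{separate}, $u\in\mathfrak n^2+(G_1,\dots,G_k)$, so its image in $\cO$ lies in $\mathfrak m^2$. Therefore $\Xi$ spans the dual of $\mathfrak m/\mathfrak m^2$.

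Each $\xi$ induces a $\kappa$-linear derivation of degree $-1$ of $\mathrm{gr}_{\mathfrak m}\cO$. Hence the kernel of $\mathrm{Sym}(\mathfrak m/\mathfrak m^2)\to\mathrm{gr}_{\mathfrak m}\cO$ is stable under all partial derivatives, and so it is zero. Thus $\cO$ is regular. The formula for the order follows by differentiating the initial form of $u$.
\end{proof}

In particular $C$ lies in a unique component $B$ of $Y\cap H$, along which $Y\cap H$ is generically reduced. Its dimension is $b=n-1$ and its degree is at most $Kd$. Let $\tilde B\subset\tilde H$ be its strict transform, and let $\ord_C$ be the order in the regular local ring $\cO_{B,C}$.

Let us see how $\Xi$ acts on $\tilde B$. Near $E$, the local rings of $\tilde H$ are localizations of rings $\cO_{H,p}[u_2/u_1,\dots,u_r/u_1]$, where $E$ is given by $u_1=0$. For $\partial\in\mathfrak D$, the derivation $u_1\partial$ preserves such a ring and the ideal $(u_1)$. Thus $\partial$ maps $\cO(-jE)$ to $\cO(-(j-1)E)$. Moreover each $\xi\in\Xi$ preserves the ideal of $B$. So, for any vector bundle $\mathcal A$ on $H$ defined over $k_0$, we get operators
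\begin{equation}\label{act}
\xi:H^0(\tilde B,\mathcal A(-jE))\to H^0\big(\tilde B,\mathcal A(-jE)\otimes\cO(eh+E)\big).
\end{equation}
Since $f$ is nef, the twist has small degree on our curve:
\begin{equation}\label{cost}
(eh+E)\cdot C'\leqslant (e+1)(h\cdot C').
\end{equation}

\begin{lemma}\label{multiplicity}
There is a sequence $\mu\to0$ such that $\ord_Cs\leqslant\mu m$ for all $m\geqslant1$ and all nonzero $s\in H^0(\tilde B,mh)$.
\end{lemma}

\begin{proof}
We may assume $b\geqslant2$. It is enough to treat restrictions of forms. Indeed $\bigoplus_m H^0(\tilde B,mh)$ is finite and birational over the homogeneous coordinate ring of $B$, so there is a form $Q\neq0$ on $B$ such that all the $Qs^j$ are restrictions of forms. One then lets $j$ tend to infinity.

Suppose that, along a subsequence, there are forms $P$, nonzero on $B$, with $\ord_CP>\gamma\deg P$ for a fixed $0<\gamma\leqslant1$. Put $m=\deg P$ and $T=\lfloor\gamma m/N\rfloor$. Replacing $P$ by a power, we may assume $T\geqslant \gamma m/(2N)$. For $0\leqslant i<N$, let $Z_i\subset B$ be the common zero set of all the $\xi_1\cdots\xi_jP$ with $0\leqslant j\leqslant iT$. These sets decrease and contain $C$, and $Z_0\neq B$. The largest dimension of a component of $Z_i$ containing $C$ lies between $1$ and $N-2$. So for some $i$, the sets $Z_i$ and $Z_{i+1}$ have a common component $B'\supset C$. Let $k\geqslant1$ be its codimension in $B$.

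The equations of $Z_i$ have degree at most $(1+e)m$. By Lemma \ref{fields}, they vanish to order at least $T$ along $B'$. Take $k$ general forms of degree $(1+e)m$ in the ideal that they generate. Then $B'$ is a proper component of their intersection with $B$, of multiplicity at least $T^k$. The refined B\'ezout theorem (\cite{Ful98}, 12.3 and 12.4) gives
$$T^k\deg B'\leqslant\big((1+e)m\big)^k\deg B.$$
Hence $\deg B'/d$ is bounded. By Lemma \ref{lowdegree}, $B'$ lies in a variety of bounded degree and of dimension at most $b-k+1<n$. This contradicts the choice of $n$.
\end{proof}

As $E$ is contracted to points in $H$, we have
\begin{equation}\label{numbers}
h^i\cdot f^{b-i}\cdot\tilde B=\deg B\qquad\text{for }1\leqslant i\leqslant b.
\end{equation}

\begin{lemma}\label{vertical}
We have $b\geqslant2$, and $\tilde B=\varphi^{-1}(B_0)$ for a subvariety $B_0\subset\PP^{N-2}$ of dimension $b-1$.
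\end{lemma}

\begin{proof}
Suppose that $\varphi$ is generically finite on $\tilde B$. Composing with a general projection gives a morphism $\psi:\tilde B\to\PP^b$ of degree $f^b\cdot\tilde B$. Take a very general point $p\in\tilde B$ and a line through $\psi(p)$. A component through $p$ of the preimage of this line is a moving curve, and it maps onto the line with degree at most $\deg\psi$. By Lemma \ref{gonality}, $f^b\cdot\tilde B\geqslant d/2$.

Put $k=3NK$. By (\ref{numbers}) and Theorem \ref{morse}, $kf-h$ is big on $\tilde B$. Let $s$ be a nonzero section of some $m(kf-h)$, and let $j=\ord_Cs$. Lemma \ref{multiplicity} gives $j\leqslant\mu mk$. Some $\xi_1\cdots\xi_js$ does not vanish on $C$, so (\ref{bad}), (\ref{act}) and (\ref{cost}) give
$$0\leqslant m(kf-h)\cdot C'+j(eh+E)\cdot C'\leqslant m\big(k\varepsilon-1+\mu k(e+1)\big)(h\cdot C').$$
This is impossible once $\varepsilon$ and $\mu$ are small.

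Thus $B_0=\varphi(\tilde B)$ has dimension $b-1$. Since $\varphi$ is flat with integral fibres, $\varphi^{-1}(B_0)$ is integral and equals $\tilde B$. If $b$ were $1$, then $C$ would be a fibre, and (\ref{bad}) would contradict Proposition \ref{plane}.
\end{proof}

\begin{lemma}\label{sections}
For every $\eta>0$ there is a positive integer $\lambda$, depending only on $\eta$ and $N$, with the following property. For each term of the sequence there are infinitely many $m$ such that the global sections on $\tilde B$ of
$$\cF=S^m\cE\otimes\cO\big(m(\lambda d f-\tau h)\big)$$
generate a subsheaf of rank at least $(1-\eta)R$, where $R=\binom{m+r-1}{r-1}$ is the rank of $\cF$.
\end{lemma}

\begin{proof}
Let $v$ be the degree of $\cE(-\tau)$ on a fibre of $\varphi$. Then $v=O(d^2)$, and $v\geqslant r\tau d$ by Proposition \ref{plane}. By (\ref{numbers}), $\deg B=d\deg B_0$.

We first bound $h^0(\cF)$ from below. The variety $\PP(\cE|_{\tilde B})$ has dimension $p=b+r-1$, and its tautological class $\sigma$ is nef. Apply Theorem \ref{morse} to $A=\sigma+\lambda df$ and $A'=\tau h$. Since $f^b=0$ on $\tilde B$,
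$$A^p-pA^{p-1}A'=\sum_{j=0}^{b-1}\binom pj(\lambda d)^jf^j\big(\sigma^{p-j}-(p-j)\tau h\sigma^{p-j-1}\big).$$
The term $j=b-1$ equals $\binom p{b-1}(\lambda d)^{b-1}v\deg B_0$. By (\ref{numbers}) and the estimate on Segre classes, the term of index $j\leqslant b-2$ is $O(\lambda^jd^b\deg B)$. Relative to the term $j=b-1$, this is $O(1/\lambda)$. Hence, for infinitely many $m$,
\begin{equation}\label{lower}
h^0(\cF)\geqslant\big(1-O(1/\lambda)\big)\,\frac{(m\lambda d)^{b-1}\deg B_0}{(b-1)!}\cdot\frac{vm^r}{r!}.
\end{equation}

Next we bound $h^0(\cF)$ from above. Choose coordinates $w_0,\dots,w_N$ such that $\ell=(w_2=\dots=w_N=0)$ and $F$ is monic in $w_0$. The monomials $w_0^iw_1^j$ give
$$\varphi_*\cO_{\tilde B}(kh)=\bigoplus_{i<d,\ i+j\leqslant k}\cO_{B_0}(k-i-j).$$
By (\ref{sub}), $\varphi_*\cF$ therefore embeds in a sum of line bundles $\cO_{B_0}(i)$ with $i\leqslant m(\lambda+1)d$. Let $u$ be the rank of the subsheaf of $\varphi_*\cF$ generated by global sections. This subsheaf injects into a sum of $u$ of these line bundles, so
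$$h^0(\cF)\leqslant u\,h^0\big(B_0,\cO(m(\lambda+1)d)\big).$$
Comparing with (\ref{lower}) for large $m$, we get $u\geqslant(1-O(1/\lambda))vm^r/r!$.

Let $\Gamma$ be a general fibre of $\tilde B\to B_0$. The image $U$ of $H^0(\cF)$ in $H^0(\Gamma,\cF|_\Gamma)$ has dimension $u$. By Proposition \ref{plane}, $\cE(-2\tau)$ and $\cE(-\tau)$ are $\varphi$-ample. So for large $m$, uniformly in $\Gamma$, the bundle $S^m(\cE(-2\tau))|_\Gamma$ is globally generated and $h^0(\cF|_\Gamma)=\chi(\cF|_\Gamma)\sim vm^r/r!$. Thus
$$\codim U=O(d^2mR/\lambda).$$
Let $\mathcal Q$ be the quotient of $\cF$ by the subsheaf generated by its global sections, and let $q$ be its rank. Choose $q$ sections of $S^m(\cE(-2\tau))|_\Gamma$ that are independent in $\mathcal Q(-m\tau)$ at the generic point of $\Gamma$. Multiplying them by $H^0(\Gamma,\cO(m\tau))$ gives a subspace of $H^0(\cF|_\Gamma)$ that meets $U$ trivially. For large $m$ its dimension is at least $qm\tau d/2$. Hence $q=O(R/\lambda)$, and it suffices to take $\lambda$ large.
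\end{proof}

We can now reach the contradiction. The quotient $L$ will force the wedge product of these sections to vanish along $C$ more than Lemma \ref{multiplicity} allows.

\begin{proof}[Proof of Theorem \ref{key}]
We may assume $\tau\geqslant\beta d/2$. Put $\eta=\frac13(\beta/8)^{r-1}$ and take $\lambda$ from Lemma \ref{sections}. Consider a term of the sequence with $\varepsilon(\lambda+1)d<\tau/2$, and a large $m$ given by that lemma. Put
$$j=\left\lfloor\frac{m\tau}{4d}\right\rfloor,\qquad T=\left\lfloor\frac{m\tau}{4(e+1)}\right\rfloor .$$

Let $\mathcal K$ be the kernel of $x^*\cE\to L$. The natural filtration of $x^*S^m\cE$ gives a quotient $\mathcal N$ with graded pieces $S^i\mathcal K\otimes L^{m-i}$, for $0\leqslant i\leqslant j$. Its rank is $\binom{j+r-1}{r-1}$, which is at least $2\eta R$ for large $m$. By (\ref{sub}) and (\ref{bad}), and since $\deg L\geqslant0$, every invertible subsheaf of $\mathcal N$ has degree at most
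$$jd\,(h\cdot C')+m\deg L\leqslant m(\tau/4+\varepsilon d)(h\cdot C').$$
Take $s\in H^0(\cF)$ and $0\leqslant k\leqslant T$. By (\ref{act}), a derivative $\xi_1\cdots\xi_ks$ induces a section of $\mathcal N$ twisted by a line bundle. By (\ref{bad}) and (\ref{cost}), this line bundle has degree at most
$$m(\varepsilon\lambda d-\tau+\tau/4)(h\cdot C').$$
The sum of these two bounds is negative, so the induced section is zero.

Near the generic point of $C$, trivialize $\cE$ and $\cO(1)$ over $k_0$. Sections of $\cF$ become vectors with $R$ entries in $\cO_{B,C}$, and $\Xi$ acts on them componentwise. We have just shown that all their derivatives of order at most $T$, restricted to $C$, lie in one subspace $W\subset\CC(C')^R$, with $\dim W\leqslant(1-2\eta)R$.

Choose generically independent sections $s_1,\dots,s_t$ of $\cF$ with $t\geqslant(1-\eta)R$, and put $w=s_1\wedge\dots\wedge s_t$. By the Leibniz rule, a derivative of $w$ is a sum of wedge products of derivatives of the $s_i$. In a term that does not vanish on $C$, at most $\dim W$ factors can lie in $W$. So at least $\eta R$ factors have been differentiated more than $T$ times. By Lemma \ref{fields},
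$$\ord_Cw\geqslant\eta R(T+1)\geqslant\frac{\eta Rm\tau}{4(e+1)}.$$
On the other hand, by (\ref{sub}), $\Lambda^t\cF$ embeds in a sum of copies of the line bundle $\cO_{\tilde B}(tm(\lambda d+d-\tau)h)$. Lemma \ref{multiplicity}, applied to a nonzero component of $w$, gives
$$\ord_Cw\leqslant\mu Rm(\lambda+1)d.$$
Therefore
$$\mu\geqslant\frac{\eta\beta}{8(NK+1)(\lambda+1)},$$
which contradicts $\mu\to0$.
\end{proof}

\section{Ampleness of the cotangent bundle}

Let $\pi:\PP(\Omega_{\PP^N})\to\PP^N$ be the projection, and let $\sigma$ be the tautological class of $\Omega_{\PP^N}(2)$. The variety $\PP(\Omega_{\PP^N})$ parametrizes pointed lines, and $\sigma$ is the pullback of the Pl\"ucker class (see \cite{Bro10}, Section 6). So $\sigma$ is nef and $\sigma+h$ is ample. Both classes are invariant under $G$. For a smooth $X\subset\PP^N$, we view $\PP(\Omega_X)$ inside $\PP(\Omega_{\PP^N})$.

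\begin{theorem}\label{main}
There is a constant $\delta$, depending only on $N$, with the following property. Let $a\geqslant0$ be an integer. Let $H_1,\dots,H_c\subset\PP^N$ be arbitrary smooth hypersurfaces of degrees at least $\delta(a+1)$, and let $M\subset\PP^N$ be a closed subset of dimension at most $2c$. Then, for $g=(g_1,\dots,g_c)$ in a dense Zariski open subset of $G^c$, the class $\sigma-(a+2)h$ is ample on
$$Z_g(M)=\pi^{-1}(M)\cap\PP(\Omega_{g_1H_1})\cap\dots\cap\PP(\Omega_{g_cH_c}).$$
In particular, if $M$ is a smooth variety and $g$ is general, then
$$X=M\cap g_1H_1\cap\dots\cap g_cH_c$$
is smooth and $\Omega_X(-a)$ is ample.
\end{theorem}

\begin{remark}
One may take $M=\PP^N$ as soon as $c\geqslant N/2$, and the $H_i$ may all be equal. The resulting varieties are Kobayashi hyperbolic, like all varieties with ample cotangent bundle. The $g_i$ can be chosen with rational entries, since such matrices are Zariski dense.
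\end{remark}

\begin{remark}
Smoothness of the intersection is not enough, and neither are general diagonal translates. Let $X$ be a smooth intersection of diagonal translates of a Fermat hypersurface, with $\dim X\geqslant2$. Multiplying $z_0$ by a primitive $d$-th root of unity preserves $X$ and fixes $D=X\cap(z_0=0)$ pointwise. So the conormal bundle $\cO_D(-1)$ is a direct summand of $\Omega_X|_D$, and $\Omega_X$ is not nef.
\end{remark}

We will use that ampleness on the fibres of a proper morphism is an open condition on the base (\cite{Laz04}, 1.2.17). Consequently, in a projective family over a variety, a class that is nef on one fibre is nef on a very general fibre. The next lemma says that a translate of $H$ does the work of two hyperplanes. The constants $\alpha$ and $d_0$ are those of Theorem \ref{key}.

\begin{lemma}\label{degeneration}
Let $H$ be a smooth hypersurface of degree $d\geqslant d_0$, and let $0\leqslant\theta\leqslant d$ be rational. Let $Z\subset\PP(\Omega_{\PP^N})$ be closed, and let $\Lambda\subset\PP^N$ be a linear subspace of codimension two. If $\sigma-\theta h$ is nef on $Z\cap\pi^{-1}(\Lambda)$, then there is $g\in G$ such that $\sigma-\frac{\alpha\theta}2h$ is nef on $Z\cap\PP(\Omega_{gH})$.
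\end{lemma}

\begin{proof}
Choose a line $\ell$ that is generic for $H$ and disjoint from $\Lambda$. Let $g_t$ act on $V$ by multiplication by $t$ on the plane over $\ell$, and by the identity on the subspace over $\Lambda$. Then $g_0$ induces the projection from $\ell$ onto $\Lambda$. Let $\mathcal W\subset Z\times\PP(\Omega_H)\times\mathbb A^1$ be the closure of
$$\{(p_1,p_2,t)\ :\ t\neq0,\ p_1=g_tp_2\}.$$
Write $\sigma_i$ and $h_i$ for the classes coming from the two factors, and put
$$D=\sigma_1+\sigma_2-\alpha\theta h_2 .$$
For $t\neq0$, the fibre $\mathcal W_t$ is isomorphic to $Z\cap\PP(\Omega_{g_tH})$, and $D$ restricts to $2\sigma-\alpha\theta h$. So it suffices to show that $D$ is nef on $\mathcal W_0$.

Let $C'$ be the normalization of a curve in $\mathcal W_0$. If $h_2\cdot C'=0$, then $D\cdot C'\geqslant0$ because $\sigma$ is nef. Otherwise $x=\pi(p_2)$ is a nonconstant map $C'\to H$, and $p_2$ gives a line bundle quotient of $x^*\cE$ of degree $\sigma_2\cdot C'$. The map $(y,t)\mapsto g_ty$ is regular on $(\PP^N\setminus\ell)\times\mathbb A^1$. Hence $\pi(p_1)$ is the projection of $x$ from $\ell$. Therefore $p_1$ takes values in $Z\cap\pi^{-1}(\Lambda)$ and $h_1\cdot C'=f\cdot C'$, so that
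$$\sigma_1\cdot C'\geqslant\theta\,(f\cdot C').$$
By Theorem \ref{key}, one of the two nonnegative numbers $\sigma_1\cdot C'$ and $\sigma_2\cdot C'$ is at least $\alpha\theta\,(h_2\cdot C')$. Thus $D\cdot C'\geqslant0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For the first assertion we may discard some of the hypersurfaces and assume $c\leqslant N$. Put $\delta=\max\{d_0,\,3(2/\alpha)^N\}$ and $\theta_j=(\alpha/2)^j\delta(a+1)$.

We claim that, for $0\leqslant j\leqslant c$ and any closed $M$ of dimension at most $2j$, there are $g_1,\dots,g_j$ such that $\sigma-\theta_jh$ is nef on $Z_{(g_1,\dots,g_j)}(M)$. For $j=0$ the set $M$ is finite, so $h$ is trivial on $\pi^{-1}(M)$ and the claim holds. For $j\geqslant1$, choose $\Lambda$ of codimension two with $\dim(M\cap\Lambda)\leqslant2j-2$. By induction, take $g_1,\dots,g_{j-1}$ suitable for $M\cap\Lambda$. Lemma \ref{degeneration}, applied to $H_j$ and $Z=Z_{(g_1,\dots,g_{j-1})}(M)$, then gives $g_j$.

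We have found one $g\in G^c$ such that $\sigma-\theta_ch$ is nef on $Z_g(M)$. Since $\theta_c>a+2$, the class $\sigma-(a+2)h$ is a combination, with positive coefficients, of this class and of $\sigma+h$. So it is ample on $Z_g(M)$. The $Z_g(M)$ are the fibres of a proper morphism to $G^c$, and the first assertion follows by openness.

If $M$ is smooth and $g$ is general, then $X$ is smooth by Kleiman's transversality theorem. We have $\PP(\Omega_X)\subset Z_g(M)$, and $\sigma-(a+2)h$ restricts to the tautological class of $\Omega_X(-a)$.
\end{proof}

When $c<N/2$, ampleness is excluded by Schneider's theorem, but a partial positivity remains.

\begin{corollary}
Let $H_1,\dots,H_c$ be as in Theorem \ref{main}, with $2c\leqslant N$. Let $X=g_1H_1\cap\dots\cap g_cH_c$ with $g$ general. Then, for every vector bundle $\mathcal G$ on $X$ and $m\gg0$,
$$H^q\big(X,S^m(\Omega_X(-a))\otimes\mathcal G\big)=0\qquad\text{for all }q>N-2c.$$
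\end{corollary}

\begin{proof}
Fix linear subspaces $M_0\subset\dots\subset M_{N-2c}=\PP^N$ with $\dim M_i=2c+i$. For general $g$, the intersections $X_i=X\cap M_i$ are transverse, and $\Omega_X(-a)|_{X_0}$ is ample by Theorem \ref{main}. Put $\mathcal G_m=S^m(\Omega_X(-a))\otimes\mathcal G$. We claim that, for $m\gg0$, $H^q(X_i,\mathcal G_m(t))=0$ for all $q>i$ and $t\geqslant0$. For $i=0$ this is Fujita's vanishing theorem (\cite{Laz04}, 1.4.35) on $\PP(\Omega_X|_{X_0})$. If the claim holds for $i-1$, then for $q>i$ the group $H^q(X_i,\mathcal G_m(t))$ injects into $H^q(X_i,\mathcal G_m(t+1))$. It is therefore zero, by Serre vanishing.
\end{proof}

\begin{thebibliography}{BDELU17}

\bibitem[ACGH85]{ACGH85} E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris, \emph{Geometry of algebraic curves I}, Springer, 1985.

\bibitem[BDELU17]{BDELU17} F.~Bastianelli, P.~De Poi, L.~Ein, R.~Lazarsfeld, B.~Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. 153 (2017).

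\bibitem[Bro10]{Bro10} D.~Brotbek, \emph{Some remarks on generic complete intersection varieties}, arXiv preprint, 2010.

\bibitem[Bro14]{Bro14} D.~Brotbek, \emph{Hyperbolicity related problems for complete intersection varieties}, Compos. Math. 150 (2014).

\bibitem[Bro16]{Bro16} D.~Brotbek, \emph{Symmetric differential forms on complete intersection varieties and applications}, Math. Ann. 366 (2016).

\bibitem[BD18]{BD18} D.~Brotbek, L.~Darondeau, \emph{Complete intersection varieties with ample cotangent bundles}, Invent. Math. 212 (2018).

\bibitem[CY25]{CY25} N.~Chen, D.~Yang, \emph{Subvarieties of low degree on general hypersurfaces}, arXiv:2510.11865.

\bibitem[CR18]{CR18} I.~Coskun, E.~Riedl, \emph{Effective bounds on ampleness of cotangent bundles}, arXiv:1810.07666.

\bibitem[Deb05]{Deb05} O.~Debarre, \emph{Varieties with ample cotangent bundle}, Compos. Math. 141 (2005).

\bibitem[DI05]{DI05} O.~Debarre, E.~Izadi, \emph{Ampleness of intersections of translates of theta divisors in an abelian fourfold}, arXiv:math/0506374.

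\bibitem[Den20]{Den20} Y.~Deng, \emph{On the Diverio--Trapani conjecture}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle, R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[Ful98]{Ful98} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[HL10]{HL10} D.~Huybrechts, M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[Mat86]{Mat86} H.~Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem[Sch92]{Sch92} M.~Schneider, \emph{Symmetric differential forms as embedding obstructions and vanishing theorems}, J. Algebraic Geom. 1 (1992).

\bibitem[Xie18]{Xie18} S.-Y.~Xie, \emph{On the ampleness of the cotangent bundles of complete intersections}, Invent. Math. 212 (2018).

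\end{thebibliography}

\end{document}
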